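\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Sd}{\mathcal{S}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{Algebraicity of the Horn hypergeometric functions of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that there is a finite Schwarz list in every number of variables. For each $m$, a finite and computable set of products of Gamma functions gives, by linear substitutions, all algebraic Horn series in $m$ variables, of any order and for resonant as well as non-resonant parameters. A similar finiteness theorem holds for the hypergeometric systems of any bounded Hodge level.
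\end{abstract}

\section{Horn series and hypergeometric systems}

\subsection{Introduction}

Up to a constant, the $n$-th coefficient of the Gauss function $F(a,b,c|z)$ is
\[
\frac{\Gamma(a+n)\Gamma(b+n)}{\Gamma(c+n)\Gamma(1+n)}.
\]
Replacing $n$ by a vector $s\in\Z^m$ and allowing any number of Gamma factors, one arrives at the Horn series
\begin{equation}\label{eq:horn}
\sum_s R(s)\,\lambda^s\,\frac{\prod_i\Gamma(L_i(s))}{\prod_j\Gamma(M_j(s))}\,z^s .
\end{equation}
Here $R$ is a rational function and the $L_i$ and $M_j$ are affine linear with integral slopes. We take their constant terms to be rational, and we consider the non-confluent case, in which $\sum L_i-\sum M_j$ is constant. The Appell--Lauricella functions and the complete Horn functions are examples of order two. In higher order one finds the $\Gamma$-series of all GKZ systems \cite{GKZ} and the roots of general sparse polynomials \cite{St}.

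Schwarz \cite{Sch} determined the algebraic Gauss functions, and Beukers and Heckman \cite{BH} the irreducible algebraic functions ${}_nF_{n-1}$. Both answers consist of a few families with free parameters and finitely many sporadic cases. In several variables, Beukers \cite{Be} gave a criterion that decides whether a given non-resonant GKZ system is algebraic. Bod \cite{Bod1} used it to list the algebraic Appell--Lauricella and Horn functions, completing work that includes \cite{CW,Ka}, and later treated planar configurations \cite{Bod2}. These lists do not tell us whether anything finite remains when the order grows. They also exclude resonant parameters, although many natural algebraic series, such as those of Lagrange inversion in several variables, are resonant. The closest finiteness results concern integral ratios of factorials in one variable. Bell and Bober \cite{BB} bound the number of factorials in terms of the height, Borisov \cite{Bor} and Soundararajan \cite{So} show that the ratios lie in finitely many linear families, and Bober \cite{Bob} lists those of height one.

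Our aim is to prove that the answer always has the shape found by Schwarz. Theorem~\ref{thm:main} gives, for every $m$, a finite computable set $\Sd_m$ of products $C(t)$ of Gamma functions with the following properties.
\begin{itemize}
\item Up to the multiplication and reflection formulas, the Gamma quotient of every algebraic Horn series in $m$ variables is $C(Ps+\beta)$, with $C\in\Sd_m$, $P$ an integral matrix and $\beta$ a rational vector.
\item Conversely, the irreducible system attached to any such product has only algebraic solutions.
\item All these solutions come from finitely many algebraic functions on finitely many varieties of dimension $m$, by multiplying with a radical and solving monomial equations.
\end{itemize}
There is no hypothesis on the order or on resonance. We also obtain finite lists for the Horn series of bounded height with bounded denominators (Theorem~\ref{thm:seeds}), and for the systems of bounded Hodge level (Theorem~\ref{thm:level}). As far as we know, for general rational parameters these two results are new already when $m=1$.

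The main step is Theorem~\ref{thm:length}. It implies that an algebraic Horn series in $m$ variables can be written with only $O_\eps(m^{2+\eps})$ Gamma factors. The idea of using the mean square of Landau's step function is taken from \cite{BB,So}, and our induction over the primes is modelled on Loxton's theorem on sums of roots of unity \cite{Lo}. The proof gives an algorithm for $\Sd_m$, but not a practical one, and we do not write the list out for $m\geq2$.

\subsection{The system of a Gamma product}

Put $\psi(x)=\{x\}-\frac12$ for $x\in\R\setminus\Z$, and $\TT=\R/\Z$.

\begin{defn}
A \emph{Gamma product} in $m$ variables is an expression
\[
c(s)=\prod_{i=1}^N\Gamma(b_i\cdot s+\gamma_i),\qquad b_i\in\Z^m,\quad \sum_i b_i=0,\quad \gamma_i\in\Q,
\]
in which $\gamma_i\notin\Z$ whenever $b_i=0$. Only the classes of the $\gamma_i$ modulo $\Z$ will matter. The \emph{conjugates} $c^{(k)}$ are obtained by replacing each $\gamma_i$ by $k\gamma_i$, for $k$ coprime to the denominators. A \emph{specialization} of a Gamma product $C(t)$ is a Gamma product of the form $C(Ps+\beta)$, with $P$ an integral matrix and $\beta$ a rational vector.
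\end{defn}

When convenient we take $k$ coprime to further integers. This does not change the set of conjugates.

\begin{defn}
The \emph{Landau function} of $c$ is $\Phi_c(x)=\sum_i\psi(b_i\cdot x+\gamma_i)$. It is a locally constant function on the complement in $\TT^m$ of the \emph{walls} $b_i\cdot x+\gamma_i\in\Z$. We put $\osc(c)=\max\Phi_c-\min\Phi_c$. The \emph{width} of $c$ is the largest of the numbers $\osc(c^{(k)})$.
\end{defn}

A \emph{block} is the indicator function of a coset of a finite subgroup of $\Q/\Z$. Choose a primitive vector $u$ on each rational line in $\R^m$. To a factor $\Gamma(au\cdot s+\gamma)$ with $a\neq0$ we attach the block $\{\delta: a\delta=\gamma\}$, multiplied by the sign of $a$. Let $\nu_u\in\Z[\Q/\Z]$ be the sum of the signed blocks of the factors of $c$ in direction $u$. The distribution relation for $\psi$ gives
\begin{equation}\label{eq:lines}
\Phi_c(x)=\text{const}+\sum_u\sum_{\delta}\nu_u(\delta)\,\psi(u\cdot x+\delta).
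\end{equation}
Two Gamma products are \emph{equivalent} if they have the same $\nu_u$, that is, if their Landau functions differ by a constant. They then have the same width. By the multiplication and reflection formulas, their quotient is the product of a rational function, an exponential $\lambda^s$ and a periodic function.

Let $T=(\C^*)^m$, and let $D=\C[z^{\pm1}]\langle\theta\rangle$, with $\theta_j=z_j\partial/\partial z_j$, be its ring of differential operators. It acts on $\C(s)c$ as on the coefficients of a series: $\theta_j$ is multiplication by $s_j$, and $(z_jg)(s)=g(s-e_j)$.

This module has a geometric source. After adding constant factors to $c$, we may assume that $\sum\gamma_i\in\Z$ and that at least one factor is constant. Put
\[
H=\Bigl\{u\in\mathbb P^{N-1}:\ \sum u_i=0,\ \prod u_i\neq0\Bigr\},\qquad \phi:H\to T,\quad \phi(u)=\prod u_i^{-b_i}.
\]
Let $\LL$ be the rank one connection on $H$ generated by $\prod u_i^{\gamma_i}$, and let $K=\phi_+\LL$. The next lemma is essentially due to Loeser and Sabbah \cite{LS}.

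\begin{lem}\label{lem:module}
\textit{(i)} The module $\C(s)c$ has a smallest non-zero $D$-submodule $\HH(c)$, which is simple and regular holonomic. It is the only composition factor $M$ of the cohomology of $K$ with $\C(s)\otimes_{\C[\theta]}M\neq0$. It occurs once, in degree zero.

\textit{(ii)} After inverting all non-constant forms $b_i\cdot s+\gamma_i+n$ with $n\in\Z$, the $\C[s]$-module $\HH(c)$ becomes free with basis $c$.

\textit{(iii)} Let $c(s)=C(Ps+\beta)$ be a specialization, and let $q$ be the monomial map $z_j=\prod_i x_i^{P_{ij}}$. Then $\HH(c)$ is a composition factor of the cohomology of $q_+(\HH(C)\otimes x^{-\beta})$.
\end{lem}

\begin{proof}
\textit{(i)} The complex $\C(s)\otimes K$ computes the cohomology of $H$ with coefficients in $\prod u_i^{b_i\cdot s+\gamma_i}$. This cohomology is one-dimensional and lies in the middle degree, and Dirichlet's integral identifies it with $\C(s)c$. So exactly one composition factor survives. Being simple, it has no $\C[\theta]$-torsion, and it embeds in $\C(s)c$. Any two non-zero submodules of $\C(s)c$ intersect, so it is the smallest one.

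\textit{(ii)} Let $\mathcal O$ be the localized ring. Then $\mathcal Oc$ is a $D$-module, so it contains $\HH(c)$. Hence $\mathcal O\HH(c)=Ic$ for a non-zero ideal $I$ that is stable under translation by $\Z^m$. The zero set of $I\cap\C[s]$ is a proper closed set stable under $\Z^m$, so it is empty.

\textit{(iii)} The direct image is the derived base change of $\HH(C)$ along $t=Ps+\beta$. None of the forms inverted in \textit{(ii)} vanishes identically under this substitution. After tensoring with $\C(s)$ we therefore obtain $\C(s)c$.
\end{proof}

We call $\HH(c)$ the \emph{irreducible system} of $c$. Let $V(c)\subseteq T$ be its support, $d(c)$ the dimension of $V(c)$, and $L(c)$ the irreducible local system that $\HH(c)$ defines on a dense open part of $V(c)$. The system has positive rank if and only if $d(c)=m$. Equivalent products have the same system, up to a rescaling of the variables.

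\begin{rmk}
The $\Gamma$-series of a GKZ system define a Gamma product $c$, whose number of variables is the rank of the lattice of relations. A non-resonant GKZ system is irreducible \cite{GKZ}, and up to a monomial factor it is the pullback of $\HH(c)$. In the resonant case $\HH(c)$ gives one of its composition factors.
\end{rmk}

\subsection{The width and the Hodge level}

We use four known facts.

\begin{itemize}
\item[(a)] Let $M$ be a regular holonomic module on a torus. For all characters $\chi$ outside a proper Zariski closed set, $M\otimes\chi$ has the same cohomology with and without compact supports. This cohomology lies in degree zero and has dimension $\dim\C(s)\otimes M$ \cite{GL,LMW}.

\item[(b)] Since $\LL$ becomes trivial on a Fermat cover, $K$ is a direct summand of a complexified complex of mixed Hodge modules \cite{Sa}. Hence $L(c)$ underlies a polarizable complex variation of Hodge structure. As $L(c)$ is irreducible, this structure is unique up to a shift \cite[Proposition 1.13]{De}. The difference $w(c)$ between its largest and smallest Hodge index is called the \emph{level}.

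\item[(c)] Let $t_1,\dots,t_N\in\Q\setminus\Z$ have integral sum, and put $\sigma=\sum\{t_i\}$. The cohomology of $H$ with coefficients in $\prod u_i^{t_i}$ is a one-dimensional eigenspace in the cohomology of a Fermat variety. Its Hodge type is $(N-1-\sigma,\sigma-1)$, up to a conjugation that depends only on conventions \cite{Sh}.

\item[(d)] Let $g$ be a non-degenerate Laurent polynomial in $n$ variables with $n$-dimensional Newton polytope $\Delta$, and let $Z$ be its zero set in the torus. In the weight $n-1$ part of the primitive cohomology of $Z$ in degree $n-1$, the piece of type $(n-k,k-1)$ is spanned by the residues of the forms $g^{-k}y^a\,dy/y$, where $a$ is an interior lattice point of $k\Delta$ \cite[\S\S8--9]{Ba}.
\end{itemize}

By (a) and Lemma~\ref{lem:module}, for general $x\in\Q^m$ the cohomology of $\HH(c)\otimes z^{-x}$ is the line in (c) with $t_i=b_i\cdot x+\gamma_i$. Two things follow. As a factor of $K$, the module $\HH(c)$ has weight $N-2$. Moreover, the Hodge index of its twisted cohomology is $\pm\Phi_c(x)$ plus a constant, where the sign and the constant do not depend on $x$.

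\begin{lem}\label{lem:upper}
Let $j:U\to T$ be a smooth affine locally closed subvariety of dimension $d$. Let $M$ be a variation of level at most $w$ on $U$ that is a summand of a complexified polarizable rational variation. If $\HH(c)$ is a composition factor of $j_+M$, then $\osc(c)\leq d+w$.
\end{lem}

\begin{proof}
For general rational $x$, fact (a) shows that the cohomology of $\HH(c)\otimes z^{-x}$ is a subquotient of $H^d(U,M\otimes z^{-x})$. By (b), the Hodge indices agree up to a shift that is independent of $x$. The logarithmic de Rham complex shows that the Hodge indices of $H^d(U,M\otimes z^{-x})$ lie in a fixed interval of length $d+w$. General rational points are dense in $\TT^m$.
\end{proof}

\begin{lem}\label{lem:formula}
For every Gamma product, $\osc(c)=d(c)+w(c)$.
\end{lem}

\begin{proof}
Write $d=d(c)$. Lemma~\ref{lem:upper}, applied to an open part of $V(c)$, gives one inequality.

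For the other, choose a coordinate projection $q:T\to(\C^*)^d$ that is generically finite on $V(c)$. Fix a general fibre $F$ of $q$, and then a general $x\in\Q^m$. Put $Z=\phi^{-1}(F)$ and $t_i=b_i\cdot x+\gamma_i$. The restriction of $\HH(c)$ to $F$ is supported on finitely many points. By (a), applied on $F$ to all composition factors of $K$, a fibre of $L(c)$ is a subquotient of the cohomology of $Z$ in degree $N-2-d$ with coefficients in $\prod u_i^{t_i}$. It has weight $N-2-d$.

Let $\Lambda\subset\Z^N$ be the saturation of the lattice of exponents of the $d$ monomials that make up $q\circ\phi$. Put $r=N-d$, and let $a_i$ be the image of $e_i$ in $\Z^N/\Lambda=\Z^r$. The \emph{degree} on $\Z^r$ is the linear form with value $1$ on all $a_i$. Then $Z$ is a disjoint union of general hypersurfaces $\sum z_iy^{a_i}=0$ in tori of dimension $r-1$, and the local system on each of them has exponent $\alpha=\sum t_ia_i$. Since $c$ has a constant factor, $\alpha\notin\Z^r$, so the twisted cohomology is primitive.

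Suppose that the type $(r-1-k,k-1)$ occurs in $L(c)$. We apply (d) on a finite cover of the torus that trivializes the local system. Up to interchanging the roles of $\alpha$ and $-\alpha$ throughout, it shows that $\alpha+\Z^r$ contains an interior point of the cone $\sum\R_{\geq0}a_i$ of degree $k$. Write this point as $\sum t_i'a_i$ with all $t_i'>0$. Then $t_i'\equiv b_i\cdot x'+\gamma_i\pmod\Z$ for some $x'\in\R^m$. Moving $x'$ slightly off the walls keeps the $t_i'$ positive and does not change their sum. Hence
\[
k=\sum t_i'\geq\sum\{t_i'\}\geq N/2+\min\Phi_c .
\]
The complex conjugate class has exponent $-\alpha$ and corresponds to the degree $r-k$. The same argument gives $r-k\geq N/2-\max\Phi_c$. So $k$ lies in an interval of length $\osc(c)-d$.
\end{proof}

\begin{cor}\label{cor:criterion}
The width of $c$ is at least $d(c)$, with equality if and only if $L(c)$ has finite monodromy.
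\end{cor}

\begin{proof}
The constructible complex corresponding to $K$ is defined over a ring of cyclotomic integers, and its Galois conjugates belong to the products $c^{(k)}$. By the uniqueness in Lemma~\ref{lem:module}\textit{(i)} and fact (a), $L(c)$ has its traces in this ring, and its conjugates are the $L(c^{(k)})$. They all have the same support. If all of them have level zero, then all are unitary, and the monodromy is finite. Conversely, finite monodromy gives level zero by the uniqueness in (b). Now apply Lemma~\ref{lem:formula}.
\end{proof}

For $m=1$, Lemma~\ref{lem:formula} is contained in Fedorov's theorem \cite{Fe}. For non-resonant parameters, the corollary is a form of the criteria in \cite{BH,Be}.

\section{The Gamma products of bounded width}

\subsection{The number of factors}

For $\nu\in\Z[\Q/\Z]$, let $\ell(\nu)$ be the least number of terms needed to write $\nu$ as a signed sum of blocks. Put $\hat\nu(n)=\sum_\delta\nu(\delta)e^{2\pi in\delta}$ and
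\[
Q(\nu)=\frac6{\pi^2}\sum_{n\geq1}\frac1{n^2}\,\mathbb E_k\,|\hat\nu(kn)|^2 ,
\]
where $\mathbb E_k$ is the average over the units modulo a common denominator. By Parseval's formula,
\begin{equation}\label{eq:parseval}
Q(\nu)=12\;\mathbb E_k\int_0^1\Bigl(\sum_\delta\nu(\delta)\psi(x+k\delta)\Bigr)^2dx .
\end{equation}
Every block has $Q=1$. We want to bound $\ell$ in terms of $Q$, uniformly in the denominator.

\begin{lem}\label{lem:product}
Let $\delta-\delta'$ have order $d$. The bilinear form associated with $Q$ takes the value $\prod_{p^j\|d}(-p^{1-2j})$ on the indicator functions of $\delta$ and $\delta'$.
\end{lem}

\begin{proof}
The average of $e^{2\pi ikn(\delta-\delta')}$ is the Ramanujan sum $\sum_{e|(d,n)}e\,\mu(d/e)$ divided by $\varphi(d)$. Summing over $n$, we find the value $\varphi(d)^{-1}\sum_{e|d}\mu(d/e)/e$. This is multiplicative in $d$ and equals $-p^{1-2j}$ for $d=p^j$.
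\end{proof}

So we can treat one prime at a time. Let $G_p=\Z[1/p]/\Z$. A \emph{ball} is a coset of a finite subgroup of $G_p$. Each ball $B$ lies in a unique ball $B^+$ that is $p$ times as large. Give an unordered pair $\{x,y\}$ of distinct points the \emph{mass} $\omega(x,y)=p^{1-2j}$, where $p^j$ is the order of $x-y$. A pair \emph{crosses} $B$ if exactly one of its points lies in $B$.

\begin{lem}\label{lem:mass}
The pairs that cross a given ball have total mass $1$. The pairs that cross two given distinct balls have total mass at most $1/p$.
\end{lem}

\begin{proof}
Let $x$ lie in a ball $B'$ of size $p^i$. The pairs $\{x,y\}$ with $y\notin B'$ have mass
\[
\sum_{j>i}(p^j-p^{j-1})p^{1-2j}=p^{-i}.
\]
This gives the first claim, and the value $|B|/|B'|$ for two balls $B\subsetneq B'$. For disjoint balls the mass is $|B||B'|p^{1-2j}$, where $p^j\geq p\max(|B|,|B'|)$.
\end{proof}

Fix $0<\vartheta<1$. Let $E$ be an abelian group with a function $\ell:E\to\Z_{\geq0}$ that is even, subadditive, and vanishes only at $0$. Then $\|v\|=\ell(v)^\vartheta$ is subadditive as well. For a finitely supported function $f:G_p\to E$, put
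\[
\En(f)=\sum_{\{x,y\}}\omega(x,y)\,\|f(x)-f(y)\| .
\]
A \emph{representation} of $f$ is a finite expression $f=\sum_j1_{B_j}v_j$ with balls $B_j$ and elements $v_j\in E$.

\begin{lem}\label{lem:rounding}
Every $f$ has a representation with $\sum_j\|v_j\|\leq3\,\En(f)$.
\end{lem}

\begin{proof}
Choose a point $x_B$ uniformly at random in every ball $B$, independently, and put $v_B=f(x_B)-f(x_{B^+})$. The expected number of balls with $f(x_B)\neq0$ is $|\operatorname{supp}f|\sum_{j\geq0}p^{-j}$, which is finite. So almost surely $f=\sum_B1_Bv_B$ is a finite telescoping sum.

Consider an ordered pair $(x,y)$ whose difference has order $p^i$. It contributes to the expectation of $\|v_B\|$ for the balls $B\ni x$ of size $p^j$ with $j\geq i-1$, each time with probability $p^{-2j-1}$. These probabilities add up to $\omega(x,y)/(1-p^{-2})$. Hence the expectation of $\sum\|v_B\|$ is $2\En(f)/(1-p^{-2})\leq3\,\En(f)$.
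\end{proof}

We cannot afford to lose a factor $3$ at every prime. The concavity of $\ell\mapsto\ell^\vartheta$ removes this loss at all large primes.

\begin{lem}\label{lem:large}
There is a computable number $p_0$, depending only on $\vartheta$, such that for $p\geq p_0$ every $f$ has a representation with $\bigl(\sum_j\ell(v_j)\bigr)^\vartheta\leq\En(f)$.
\end{lem}

\begin{proof}
Assume $f\neq0$, and choose a representation for which $\sum\|v_j\|$ is minimal. By subadditivity we may take the balls distinct and the $v_j$ non-zero. Write $\ell_j=\ell(v_j)$, $u_j=\ell_j^\vartheta$ and $L=\sum\ell_j$, and order the terms so that $\ell_1\geq\ell_2\geq\dots$. Fix an integer $J$ with $J^{1-\vartheta}\geq6$. For any pair, $f(x)-f(y)$ is a signed sum of the $v_j$ for which $B_j$ is crossed.

Let $j\leq J$, and consider the pairs for which $j$ is the smallest index of a crossed ball. By Lemma~\ref{lem:mass} they have mass at least $1-(j-1)/p$. For each of them, $\|f(x)-f(y)\|$ is at least $u_j$ minus the sum of the $u_i$ over the crossed balls with $i>j$. Their contribution to $\En(f)$ is therefore at least
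\[
\Bigl(1-\frac{j-1}p\Bigr)u_j-\frac1p\sum_{i>j}u_i .
\]

The remaining pairs contribute the same to $\En(f)$ as to $\En(g)$, where $g=\sum_{i>J}1_{B_i}v_i$. This representation of $g$ is again minimal, so Lemma~\ref{lem:rounding} gives $\En(g)\geq\frac13\sum_{i>J}u_i$. The pairs that cross one of $B_1,\dots,B_J$ contribute at most $\frac Jp\sum_{i>J}u_i$ to $\En(g)$. Adding up, we get
\[
\En(f)\geq u_1+\Bigl(1-\frac{2J}p\Bigr)\sum_{2\leq j\leq J}u_j+\Bigl(\frac13-\frac{2J}p\Bigr)\sum_{j>J}u_j .
\]

Since $\ell_j\leq L/j$, we have $u_j\geq j^{1-\vartheta}\ell_jL^{\vartheta-1}$. Choose $p_0$ such that $2J/p_0\leq\min(\frac16,\,1-2^{\vartheta-1})$. Then the $j$-th term on the right is at least $\ell_jL^{\vartheta-1}$ for every $j$. Hence $\En(f)\geq L^\vartheta$.
\end{proof}

\begin{thm}\label{thm:length}
For every $\eps>0$ there is a computable constant $\kappa_\eps$ such that
\[
\ell(\nu)\leq\kappa_\eps\,Q(\nu)^{1+\eps}\qquad\text{for all }\nu\in\Z[\Q/\Z].
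\]
\end{thm}

\begin{proof}
Take $\vartheta=1/(1+\eps)$. For a finite set $S$ of primes, put $G_S=\bigoplus_{p\in S}G_p$. Define $\ell_S$ on $\Z[G_S]$ as we defined $\ell$, using only blocks in $G_S$. Let $n(S)$ be the number of primes in $S$ below $p_0$. We prove by induction on $S$ that
\[
\ell_S(\nu)^\vartheta\leq3^{n(S)}Q(\nu).
\]
For empty $S$ this says that $|a|^\vartheta\leq a^2$ for integers $a$.

Let $S=S'\cup\{p\}$, and regard $\nu$ as a function $f:G_p\to E=\Z[G_{S'}]$. We have $\sum_{y\neq x}\omega(x,y)=1$ for every $x$. Lemma~\ref{lem:product} therefore gives
\[
Q(\nu)=\sum_{\{x,y\}}\omega(x,y)\,Q\bigl(f(x)-f(y)\bigr).
\]
By induction, this is at least $3^{-n(S')}\En(f)$, where $\En$ is formed with $\ell_{S'}$.

The product of a ball and a block in $G_{S'}$ is a block in $G_S$. So every representation of $f$ gives $\ell_S(\nu)\leq\sum\ell_{S'}(v_j)$. Lemma~\ref{lem:rounding} now shows that $\ell_S(\nu)^\vartheta\leq3\,\En(f)$. For $p\geq p_0$, Lemma~\ref{lem:large} shows that $\ell_S(\nu)^\vartheta\leq\En(f)$. This completes the induction, and $n(S)<p_0$ for every $S$.
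\end{proof}

\begin{cor}\label{cor:factors}
A Gamma product of width at most $h$, in any number of variables, is equivalent to a product of at most $\kappa_\eps(3h^2)^{1+\eps}$ non-constant factors.
\end{cor}

\begin{proof}
The terms of \eqref{eq:lines} for different $u$ have disjoint Fourier supports. By \eqref{eq:parseval}, $\sum_uQ(\nu_u)$ is thus $12$ times the average over $k$ of the variance of $\Phi_{c^{(k)}}$. A function with values in an interval of length $h$ has variance at most $h^2/4$. Hence $\sum_uQ(\nu_u)\leq3h^2$, and Theorem~\ref{thm:length} gives $\sum_u\ell(\nu_u)\leq\kappa_\eps(3h^2)^{1+\eps}$. Each signed block is realized by one Gamma factor. The condition $\sum b_i=0$ is preserved, because $\sum b_i=\sum_u\deg(\nu_u)u$.
\end{proof}

The exponent $2$ is the one found by Bell and Bober \cite{BB} for ratios of factorials. These correspond to the $\nu$ that are invariant under conjugation.

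\subsection{The families}

A \emph{torsion coset} in $\TT^n$ is a set $W=\gamma+G$, where $G$ is a closed connected subgroup and $\gamma$ is rational. Its \emph{conjugates} are the cosets $k\gamma+G$, with $k$ coprime to the order of $\gamma$. For an open set $O$, we call $W$ \emph{$O$-free} if none of its conjugates meets $O$. The next lemma is a version with conjugates of a theorem of Lawrence \cite{La}. Its proof is the usual equidistribution argument for torsion points, as in \cite{Bi}.

\begin{lem}\label{lem:cosets}
Let $O\subseteq\TT^n$ be open and let $W$ be a torsion coset. There are finitely many $O$-free torsion cosets in $W$ such that every $O$-free torsion coset in $W$ lies in one of them. They can be computed if $O$ is a finite union of open rational polytopes.
\end{lem}

\begin{proof}
We use induction on $\dim W$. We may assume that $W$ itself is not $O$-free. Let $\mu_W$ be the average of the Haar measures on the conjugates of $W$. The integral of a character against $\mu_W$ is zero if the character is not constant on $W$. It is $\mu(d)/\varphi(d)$ if the character is constant on $W$ and its value has order $d$.

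Choose a continuous function $F\geq0$ supported in $O$ with $\int F\,d\mu_W=4\eta>0$. Choose a trigonometric polynomial $\sum a_\chi\chi$ that differs from $F$ by less than $\eta$. If $W_0\subseteq W$ is $O$-free, then $\int F\,d\mu_{W_0}=0$, so the integrals of the polynomial against $\mu_W$ and $\mu_{W_0}$ differ by at least $2\eta$. Characters that are constant on $W$ do not contribute to this difference. Hence some $\chi$ with $a_\chi\neq0$ is not constant on $W$ but is constant on $W_0$, with a value whose order $d$ satisfies $\varphi(d)\leq\sum|a_\chi|/2\eta$.

This places $W_0$ in one of finitely many torsion cosets of smaller dimension. For rational polytopes, each step is effective.
\end{proof}

To a Gamma product $c$ with $N$ factors we attach the torsion coset
\[
Y_c=\{(b_i\cdot x+\gamma_i)_{i}:\ x\in\R^m\}\subseteq\TT^N .
\]
The values of $\Phi_{c^{(k)}}$ are the values of $\Psi(y)=\sum\psi(y_i)$ on the corresponding conjugate of $Y_c$.

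\begin{thm}\label{thm:families}
For every $h$ there is a finite computable list of products
\[
C(t,\tau)=\prod_i\Gamma(B_i\cdot t+B_i'\cdot\tau+\gamma_i)
\]
with the following property. A Gamma product, in any number of variables, has width at most $h$ if and only if it is equivalent to a specialization of $C(\,\cdot\,,\tau)$ for some $C$ in the list and some rational vector $\tau$.
\end{thm}

\begin{proof}
By Corollary~\ref{cor:factors} it suffices to treat products with a fixed number $N$ of factors, none of them constant. Let $O$ be the set of $(y,y')\in\TT^N\times\TT^N$ with all coordinates non-zero and $\Psi(y)-\Psi(y')>h$. Then $c$ has width at most $h$ if and only if $Y_c\times Y_c$ is $O$-free. Apply Lemma~\ref{lem:cosets} to the subtorus $\sum y_i=\sum y_i'$, and let $W$ be one of the resulting cosets.

Let $G$ be the identity component of the group of all $\eta\in\TT^N$ such that both $(\eta,0)$ and $(0,\eta)$ preserve $W$. We discard $W$ if some coordinate is constant on $G$. Each of the finitely many components $Y$ of $\{y:(y,y)\in W\}$ is a torsion coset stable under $G$. Write $Y=\{\gamma+Bt+B'\tau\}$, where the columns of $B$ form a basis of the lattice of $G$. The rows of $B$ add up to zero, and we put the corresponding product $C(t,\tau)$ in the list.

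Now $Y_c\times Y_c\subseteq W$ if and only if $Y_c$ lies in one of the sets $Y$ and is a coset of a subgroup of $G$. This says that $c$ is a specialization of some $C(\,\cdot\,,\tau)$. Both implications follow.
\end{proof}

\section{The algebraic functions}

\subsection{The series with bounded denominators}

We first make \eqref{eq:horn} precise. It is enough to prescribe the coefficients on one cone.

\begin{defn}
A \emph{Horn series} is a Laurent series $f=\sum f(s)z^s$, supported in a translate of a pointed rational cone, whose coefficients on a translate of some non-empty open convex cone $\Sigma$ are
\begin{equation}\label{eq:coefficients}
f(s)=R(s)\,\lambda^s\,\frac{\prod_{i\in I}\Gamma(b_i\cdot s+\gamma_i)}{\prod_{i\notin I}\Gamma(1-b_i\cdot s-\gamma_i)} .
\end{equation}
Here $R\neq0$ is a rational function, $\lambda\in(\C^*)^m$, and $c=\prod\Gamma(b_i\cdot s+\gamma_i)$ is a Gamma product. The form $b_i\cdot s$ is positive on $\Sigma$ for $i\in I$ and negative for $i\notin I$. We call $c$ the Gamma product of $f$. The \emph{height} of $f$ is
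\[
\#\{i\notin I:\gamma_i\in\Z\}-\#\{i\in I:\gamma_i\in\Z\}.
\]
The series has \emph{bounded denominators} if its coefficients lie in a finitely generated ring.
\end{defn}

Equation \eqref{eq:coefficients} is to be read after clearing the denominator of $R$. Applying a polynomial in $\theta$ preserves algebraicity and bounded denominators, so we assume from now on that $R$ is a polynomial. By Eisenstein's theorem, algebraic series have bounded denominators.

For a Gamma product $c$ without constant factors, put $\tilde c=c\prod_{\gamma_i\notin\Z}\Gamma(-\gamma_i)$. The next lemma is the classical argument of Landau and Christol \cite{Ch}.

\begin{lem}\label{lem:landau}
Let $f$ be a Horn series of height $h$ with bounded denominators, and let $c$ be its Gamma product. Then the Landau function of every conjugate of $\tilde c$ has maximum $h/2$ and minimum $-h/2$.
\end{lem}

\begin{proof}
Near the origin these functions equal $h/2$ on $\Sigma$ and $-h/2$ on $-\Sigma$. Replacing $k$ by $-k$ and $x$ by $-x$ changes their sign. So it suffices to show that they are at most $h/2$.

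Fix a lattice point $s_1$ far inside $\Sigma$. For $s\in\Sigma$ we have $f(s_1+s)=R_1(s)\lambda^s\rho(s)$. Here $R_1$ is a non-zero polynomial, and $\rho(s)\in\Q$ is a quotient of Pochhammer symbols $(\delta)_n$ with $\delta>0$. Enlarge the ring of coefficients by the $\lambda_j^{\pm1}$, the coefficients of $R_1$ and the inverse of one of them, and map it to a number field. Then for every prime ideal $\mathfrak p$ above a large prime $p$, the numbers $R_1(s)\rho(s)$ are $\mathfrak p$-integral and $R_1\not\equiv0\pmod{\mathfrak p}$.

Fix $k$, and let $p$ be a large prime with $kp\equiv1$ modulo the denominators of the $\gamma_i$. For $n=O(p)$, the $p$-adic valuation of $(\delta)_n$ is the number of $t\in k\delta+\Z$ with $\delta/p\leq t<(\delta+n)/p$. If $n/p$ is close to $y>0$ and $y\notin k\delta+\Z$, this number equals
\[
y-\psi(y-k\delta)+\psi(0^+-k\delta).
\]
Let $x\in\Sigma$ lie off the walls of $\tilde c^{(-k)}$. We add up these contributions and use $\sum b_i=0$. For all $s$ with $s/p$ in a small box around $x$, this gives
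\[
v_p(\rho(s))=h/2-\Phi_{\tilde c^{(-k)}}(x).
\]
The number of such $s$ grows like $p^m$, and only $O(p^{m-1})$ of them are zeros of $R_1$ modulo $\mathfrak p$. Hence the right-hand side is non-negative. Finally, $\Sigma$ maps onto $\TT^m$.
\end{proof}

\begin{defn}
An \emph{$h$-seed} is a Gamma product $C$ with $|\Phi_{C^{(k)}}|\leq h/2$ for all $k$.
\end{defn}

Every specialization of an $h$-seed is an $h$-seed, and so has width at most $h$.

\begin{thm}\label{thm:seeds}
For every $h$ there is a finite computable set $\Sd_h$ of $h$-seeds with the following property. If a Horn series, in any number of variables, has bounded denominators and height at most $h$, then its Gamma product is equivalent to a specialization of an element of $\Sd_h$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:landau}, the Gamma product $c$ of the series has width at most $h$. By Corollary~\ref{cor:factors} it is equivalent to a product $c_1$ with a bounded number of factors, none of them constant. The Landau functions of $\tilde c^{(k)}$ and $\tilde c_1^{(k)}$ differ by a constant, and both are odd near the origin. They are therefore equal, and $\tilde c_1$ is an $h$-seed. Its number $N$ of factors is bounded in terms of $h$, and its parameters have integral sum.

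For each such $N$, apply Lemma~\ref{lem:cosets} to the subtorus $\sum y_i=0$ of $\TT^N$ and to the set
\[
O=\{y:\ \text{all }y_i\neq0,\ |\Psi(y)|>h/2\}.
\]
Discard the cosets on which a coordinate vanishes identically. Each remaining coset is $Y_C$ for an $h$-seed $C$, and we choose $C$ so that the columns of its matrix of slopes form a basis of the lattice of the coset. Let $\Sd_h$ be the set of these $C$. The coset $Y_{\tilde c_1}$ is $O$-free, so it lies in some $Y_C$. This means that $\tilde c_1$ is a specialization of $C$.
\end{proof}

\subsection{The Schwarz list in $m$ variables}

\begin{lem}\label{lem:expansion}
Suppose that $\HH(c)$ has a non-zero algebraic solution. Then, for some $s_0\in\Q^m$, there is an algebraic Horn series whose Gamma product is equivalent to $c(s+s_0)$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:module}\textit{(ii)}, $\HH(c)$ contains an element $g=Rc$, where $R$ is a product of forms $b_i\cdot s+\gamma_i+n$. Let $f$ be the image of $g$ under the solution. It has a Puiseux expansion supported in a translate of a pointed rational cone \cite{Mc}. The part of this expansion with exponents in one class $s_0+\Z^m$ is again algebraic and again defines a solution. We replace $f$ by a non-zero such part.

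The module $\HH(c)$ is simple and has no $\C[\theta]$-torsion. So no non-zero polynomial in $\theta$ kills $f$, and the support of $f$ is Zariski dense.

The coefficients of $f$ satisfy the same first order recurrences as $g$, and the coefficients of these recurrences are products of forms $b_i\cdot s+\text{const}$. Consider an open cone $\Sigma$ of the arrangement of hyperplanes $b_i\cdot s=0$. Far enough from the boundary of $\Sigma$, the recurrences determine the coefficients of $z^{-s_0}f$ up to one constant factor, and give them the form \eqref{eq:coefficients}. The remaining exponents lie on finitely many hyperplanes. So the constant is non-zero for some $\Sigma$.
\end{proof}

\begin{thm}\label{thm:main}
Let $m\geq1$, and let $\Sd_m$ be the finite set of Theorem~\ref{thm:seeds}.

\textit{(i)} The Gamma product of every algebraic Horn series in $m$ variables is equivalent to a specialization of an element of $\Sd_m$. It is also equivalent to a product of $O_\eps(m^{2+\eps})$ factors.

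\textit{(ii)} Let $c$ be a Gamma product in $m$ variables such that $\HH(c)$ has positive rank. The solutions of $\HH(c)$ are algebraic if and only if $c$ is equivalent to a specialization $C(Ps+\beta)$ with $C\in\Sd_m$.

\textit{(iii)} In that case $V(C)$ has dimension $m$, and $L(C)$ has finite monodromy. The monomial map $q:V(C)\to T$ defined by $P$ is generically finite. Up to a rescaling of the variables, $L(c)$ is a direct summand of $q_*(L(C)\otimes x^{-\beta})$.
\end{thm}

\begin{proof}
\textit{(i)} Let $f$ be an algebraic Horn series with Gamma product $c$ and height $h$. After rescaling the variables, we may assume that its coefficients far inside $\Sigma$ satisfy the recurrences of $Rc$. Restricting coefficients to far translates of $\Sigma$ defines a non-zero $D$-linear map $Df\to\C(s)c$. Its image contains $\HH(c)$, so $\HH(c)$ is a composition factor of $Df$.

Since $f$ is algebraic, $Df$ is a submodule of $j_+M$, where $M$ is the direct image of the structure sheaf of a finite \'etale cover of an affine open set $j:U\to T$. This variation has level zero, so Lemma~\ref{lem:upper} gives $\osc(c)\leq m$. By Eisenstein's theorem and Lemma~\ref{lem:landau}, every conjugate of $c$ has oscillation $h$. Hence $h\leq m$, and the claims follow from Theorem~\ref{thm:seeds} and Corollary~\ref{cor:factors}.

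\textit{(ii)} If the solutions are algebraic, apply \textit{(i)} to the series of Lemma~\ref{lem:expansion}, and replace $\beta$ by $\beta-Ps_0$. Conversely, a specialization of an $m$-seed has width at most $m=d(c)$. Its monodromy is finite by Corollary~\ref{cor:criterion}. As the system is regular, its solutions are algebraic.

\textit{(iii)} By Lemma~\ref{lem:module}\textit{(iii)}, the direct image of $\HH(C)\otimes x^{-\beta}$ has a composition factor with support $T$. So $q:V(C)\to T$ is dominant, and $d(C)\geq m$. But $C$ has width at most $m$. Corollary~\ref{cor:criterion} shows that $d(C)=m$ and that $L(C)$ has finite monodromy. Hence $q$ is generically finite on $V(C)$, and over an open part of $T$ the direct image is the local system $q_*(L(C)\otimes x^{-\beta})$. This local system has finite monodromy, so its composition factor $L(c)$ is a direct summand.
\end{proof}

The seeds in exactly $m$ variables account for finitely many systems, up to isogenies of the torus and monomial twists. These are the sporadic cases. The seeds in more than $m$ variables give the families with free parameters.

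\begin{rmk}
The Dirichlet product
\[
\Delta_n(t)=\Gamma(t_0)\cdots\Gamma(t_n)\,\Gamma(-t_0-\dots-t_n)
\]
is an $n$-seed, whose variety is a hyperplane. For $m=1$, the classification in \cite{BH} says that $\Delta_1$ and finitely many seeds in one variable suffice. Bod's family $F_C(r,r+\frac12,\frac12,\dots,\frac12)$ in $m$ variables \cite{Bod1} has coefficients $(2r)_{2|s|}/\prod(2s_i)!$. It is the specialization $t_0=-2r$, $t_i=-2s_i$ of $\Delta_m$.

More generally, a product $\Delta_{n_1}\cdots\Delta_{n_k}$ in disjoint sets of variables, with $\sum n_i=m$, is an $m$-seed. Its specializations give the roots of general systems of $k$ polynomial equations. For $k\geq2$ they are usually resonant.
\end{rmk}

\subsection{The systems of higher level}

Algebraic systems are those of which every conjugate has level zero. The same finiteness holds for every level.

\begin{thm}\label{thm:level}
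Fix $m\geq1$ and $w\geq0$. There is a finite computable list of products $C(t,\tau)$ with the following property. Let $c$ be a Gamma product in $m$ variables whose system has positive rank. All conjugates of $\HH(c)$ have level at most $w$ if and only if $c$ is equivalent to $C(Ps+\beta,\tau)$ for some $C$ in the list, some integral matrix $P$ and some rational vectors $\beta$ and $\tau$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:formula}, the condition says that $c$ has width at most $m+w$. Apply Theorem~\ref{thm:families}.
\end{proof}

For $m=1$ this says that the hypergeometric motives of level at most $w$, of all ranks and over all cyclotomic fields, form finitely many families.

\begin{cor}
Fix $m$ and $\rho$. Consider the systems $\HH(c)$ of positive rank in $m$ variables for which the invariant Hermitian form of every conjugate has a signature $(a,b)$ with $\min(a,b)\leq\rho$. They all belong to the finitely many families of Theorem~\ref{thm:level} with $w=2\rho$.
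\end{cor}

\begin{proof}
By Griffiths transversality, a gap in the Hodge numbers would give a proper flat subbundle. So an irreducible variation of level $w$ has $w+1$ consecutive non-zero Hodge numbers. The form has alternating signs on the Hodge pieces, whence $\lfloor(w+1)/2\rfloor\leq\rho$.
\end{proof}

The case $m=\rho=1$ contains the hyperbolic hypergeometric groups of Fuchs, Meiri and Sarnak \cite{FMS}.

\end{document}
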